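\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\LL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\om}{\omega}
\newcommand{\FS}{\omega_{FS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\title{$L^1$ and Lipschitz rigidity of symplectic structures\\ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
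\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The starting point of this paper is the project, due to Eliashberg and taken up by Bertelson and Distexhe in \cite{BD}, of doing symplectic topology with piecewise linear (PL) objects. The derivative of a PL symplectic homeomorphism is symplectic, but it jumps from one simplex to the next. If the triangulations become finer and finer while the derivatives stay bounded, one is led to \emph{Lipschitz symplectomorphisms}, that is, to bi-Lipschitz homeomorphisms $\Phi$ satisfying $\Phi^*\om=\om$ almost everywhere. (Definitions are collected in Section~\ref{defs}.)

\smallskip

The basic question is whether symplectic rigidity survives at this level of regularity. Do such maps obey Gromov's non-squeezing theorem \cite{Gromov}? Is a diffeomorphism that is a uniform limit of such maps symplectic, as in the Eliashberg--Gromov theorem \cite{Eli}?

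\smallskip

The difficulty appears as soon as one tries to smooth $\Phi$. Mollification produces maps $\psi$ for which $\psi^*\om-\om$ is small in the mean, but of order one on a set about which little is known except that its measure is small. Moser's argument, whose failure in the PL setting is discussed in \cite{BD}, does not remove such an error. Gromov's argument does not apply either, since there need not be an almost complex structure tamed by both forms. This raises a second question, which is purely smooth: does non-squeezing tolerate an error that is only small in $L^1$?

\smallskip

Few results point in this direction. M\"uller \cite{Muller} has proven non-squeezing and $C^0$-rigidity theorems for embeddings whose error is \emph{uniformly} small. Joksimovi\'c \cite{Jok} has shown that the spheres $S^{2n}$, $n\geq2$, carry no Lipschitz symplectic atlas. Sackel, Song, Varolgunes and Zhu \cite{SSVZ} have studied how much of a ball must be removed before the rest can be squeezed. They also recall Katok's observation that all but an arbitrarily small volume of a ball can be moved symplectically into a thin cylinder, which is a reason to distrust hypotheses of an integral nature. We know of no earlier non-squeezing theorem that allows an $L^1$ error, or a singular set as wild as that of a general Lipschitz map.\\

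In the first part of the paper we answer the second question in dimension four. Denote by $w$ the Gromov width, and by $B(b)$ and $Z(a)$ the standard ball and cylinder of capacities $b$ and $a$ in $(\R^4,\om_o)$.

\begin{thm}\label{L1}
Let $a,b,\eps>0$. There is a constant $C$ such that every symplectic form $\om$ on $\R^4$ that coincides with $\om_o$ outside $B(b)$ satisfies
$$
w\bigl(Z(a)\cap B(b),\,\om\bigr)\;\leq\; a+\eps+C\int_{\R^4}|\om-\om_o| .
$$
\end{thm}

No pointwise bound on $\om$, on its inverse or on its derivatives is assumed.

\smallskip

In the second part we turn to Lipschitz maps. Call a homeomorphism \emph{smoothable} if it is a uniform limit of diffeomorphisms. These diffeomorphisms are not required to be symplectic in any sense, and nothing is asked of their derivatives.

\begin{thm}\label{Lip}
Let $\Phi$ be a compactly supported smoothable Lipschitz symplectomorphism of $\R^4$. Then $w(\Phi(Z(a)),\om_o)\leq a$ for all $a>0$. Moreover, $\Phi(B(r))\subset Z(a)$ implies $r\leq a$.
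\end{thm}

Each of these two statements yields an extension of the Eliashberg--Gromov theorem.

\begin{thm}\label{EG}
\begin{enumerate}[(i)]
\item Let $\psi_j$ be diffeomorphisms of $\R^4$, supported in a common ball and converging uniformly to a diffeomorphism $\psi$. If $\psi_j^*\om_o\to\om_o$ in $L^1$, then $\psi$ is symplectic.
\item On a closed connected symplectic $4$-manifold, a diffeomorphism that is a uniform limit of smoothable Lipschitz symplectomorphisms is symplectic. The Lipschitz constants need not be bounded.
\end{enumerate}
\end{thm}

Let us state the limits of these results. They are four-dimensional, and they concern global maps rather than embeddings of a ball. We have also not been able to remove the smoothability hypothesis. It is a condition of differential topology alone. It is necessary for $\Phi$ to be a limit of smooth symplectomorphisms, and it holds for PL homeomorphisms in dimension four by the smoothing theory of Munkres and Cerf \cite{Munkres,Cerf}. It fails for some homeomorphisms of $\R^4$ \cite{DS}, but we know of no bi-Lipschitz one for which it fails.\\

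The proofs do not follow Gromov's. They rest on a complex $\Delta_d\subset\CP$ made of $d^2$ Lagrangian triangles, which Biran \cite{Biran} has shown to be a \emph{barrier}: it meets every symplectic ball of capacity greater than $1/d$. We prove that it remains a barrier when it is Lagrangian only in an integral sense. Here $H$ denotes the class of a line.

\begin{thm}\label{barrier}
For each $d\geq3$ there is a constant $C_d$ such that every symplectic form $\om$ on $\CP$ with $[\om]=H$ and $c_1(\om)=3H$ satisfies
$$
w\bigl(\CP\setminus\Delta_d,\,\om\bigr)\;\leq\;\frac1d+C_d\int_{\Delta_d}|\om| .
$$
\end{thm}

The idea is as follows. Blow up a ball of capacity $r>1/d$ that avoids $\Delta_d$, and consider a Donaldson divisor of large degree $k$. The complement of $\Delta_d$ looks like a disc bundle, and can be placed smoothly in a ruled surface. There, the adjunction inequality of Seiberg--Witten theory shows that any surface in the class of the divisor has more genus than the divisor, by at least $k(r-1/d)$. On the other hand, the divisor can be chosen to meet $\Delta_d$ in a number of points of order $k\int|\om|$, and can then be pushed off $\Delta_d$ by adding a comparable number of handles. Comparing these two numbers gives the theorem. For a Lipschitz image of $\Delta_d$ the same scheme works with only $o(k)$ additional handles.

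\smallskip

Several of the tools are borrowed. The divisors come from \cite{Don}, their transversality along a submanifold from Mohsen \cite{Mohsen}, and the sections concentrated along a Lagrangian from Auroux, Gayet and Mohsen \cite{AGM}. Playing Donaldson divisors against lower bounds for the genus goes back at least to Kronheimer \cite{Kron}, and improving the adjunction inequality by a reflection is the idea behind the symplectic genus of \cite{LiLi}. Since we need transversality constants that do not depend on the almost complex structure, we give a complete proof of the transversality statement, based on the Lov\'asz local lemma.\\

The text is arranged as follows. Section~\ref{defs} fixes notations and quotes the adjunction inequality. Section~\ref{complex} is purely topological and deals with surfaces in the complement of $\Delta_d$. Section~\ref{jiggling} contains a jiggling lemma for divisors. Theorems~\ref{barrier} and~\ref{L1} are proven in Section~\ref{integral}, and Theorem~\ref{Lip} in Section~\ref{lipschitz}. Section~\ref{consequences} derives Theorem~\ref{EG} and two further consequences.

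\section{Definitions and Notations}\label{defs}

\subsection{Symplectic topology}

We identify $\R^4$ with $\C^2$ and write $\DD(a)\subset\C$ for the open disc of area $a$ centered at $0$. Then $Z(a)=\DD(a)\times\C$ and $B(r)=\{\pi|z|^2<r\}$. A \emph{symplectic ball of capacity $r$} in a symplectic $4$-manifold is the image of $\overline{B(r)}$ under a symplectic embedding defined on a neighborhood of it. The \emph{Gromov width} $w(U,\om)$ of an open set $U$ is the supremum of the capacities of the symplectic balls it contains.

\medskip

Homology and cohomology are identified by Poincar\'e duality. The Fubini--Study form is normalized by $[\FS]=H$. For $S>0$, the map
$$
z\mapsto\Bigl[\sqrt{S/\pi-|z|^2}:z_1:z_2\Bigr]
$$
identifies $B(S)$ symplectically with the complement of a line in $(\CP,S\FS)$.

\medskip

A symplectic ball of capacity $r$ in $(M,\om)$ can be blown up (\cite{MS}, Section 7.1). The result is a symplectic form on $M\#\CPb$ that agrees with $\om$ outside an arbitrarily small neighborhood of the ball. Its class is $[\om]-rE$ and its first Chern class is $c_1(\om)-E$, where $E$ is the class of the exceptional sphere.

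\begin{df}
A \emph{Lipschitz symplectomorphism} of $(M,\om)$ is a bi-Lipschitz homeomorphism $\Phi$ of $M$ such that $\Phi^*\om=\om$ almost everywhere. A homeomorphism is \emph{smoothable} if it is a uniform limit of diffeomorphisms. When $M=\R^4$, these diffeomorphisms are required to be supported in a common ball.
\end{df}

The inverse of a smoothable Lipschitz symplectomorphism is again one. This follows from the chain rule and from the fact that, when homeomorphisms of a compact metric space converge uniformly to a homeomorphism, so do their inverses.

\subsection{Surfaces in four-manifolds}

By a \emph{surface} we mean a closed, oriented, smoothly embedded surface, possibly disconnected. The \emph{defect} of a surface $D$ in a symplectic $4$-manifold $(X,\om)$ is the integer
$$
\delta(D)=c_1(\om)\cdot D-D\cdot D-\chi(D).
$$
It vanishes when $\om$ is positive on $D$. Joining two points of $D$ by a thin tube compatible with the orientation preserves the homology class and increases $\delta$ by $2$. The only input from gauge theory is the following adjunction inequality.

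\begin{thm}[Li--Liu \cite{LiLiu}; see also \cite{LiLi}, inequality (3.2)]\label{adj}
Let $(Y,\om)$ be a closed connected symplectic $4$-manifold with $b^+=1$. If $D\subset Y$ is a connected surface of positive genus with $D\cdot D\geq0$ and $[\om]\cdot D>0$, then $\delta(D)\geq0$.
\end{thm}

A \emph{triangle} in a manifold is the image of a closed $2$-simplex under a smooth embedding defined on a neighborhood of the simplex in its plane. For a $2$-form $\om$, we denote by $\int_T|\om|$ the integral of the density $|\om|_T|$ over the triangle $T$. On a complex made of triangles, these integrals are added.

\section{A triangulated Lagrangian barrier}\label{complex}

Fix $d\geq3$ and set
$$
\Delta=\Delta_d=\bigl\{[z_0:z_1:z_2]\in\CP \;:\; z_0^d,\,z_1^d,\,z_2^d\in[0,\infty)\bigr\}.
$$
In each of the three standard affine charts, and also in $B(S)$, this set is given by $\Gamma\times\Gamma$, where $\Gamma=\{z\in\C: z^d\geq0\}$ is a union of $d$ rays. It is a cell complex whose faces are the $d^2$ triangles
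$$
\{[t_0:\zeta_1t_1:\zeta_2t_2] \;:\; t_i\geq0,\ t_0+t_1+t_2=1\},\qquad \zeta_1^d=\zeta_2^d=1 .
$$
They are Lagrangian for $\FS$, and each edge lies in $d$ of them.

The set $\{z\in S^5: z_0^d,z_1^d,z_2^d\geq0\}$ is the join of three finite sets, hence is simply connected. The complex $\Delta$ is its quotient by the free action of the $d$-th roots of unity, so that $\pi_1(\Delta)=\Z/d$.

\subsection{The complement of the complex}

Let $f=z_0^d+z_1^d+z_2^d$. The Fermat curve $\Sigma=\{f=0\}$ is smooth and disjoint from $\Delta$.

\begin{lemma}\label{flow}
Any compact subset of $\CP\setminus\Delta$ can be carried into any neighborhood of $\Sigma$ by an isotopy of $\CP$.
\end{lemma}

\begin{proof}
Let $\varphi_t$ be the descending gradient flow of $\rho=|f|^2/|z|^{2d}$ for the Fubini--Study metric. The open sets $\{\rho\circ\varphi_t<\eps\}$ increase with $t$. It therefore suffices to show that $\rho$ tends to $0$ along the trajectory of any point outside $\Delta\cup\Sigma$.

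Represent such a point by $z\in\C^3$ with $f(z)>0$. At a point of $\C^3$ where $f>0$, the Euclidean gradient of $\log\rho$ is a positive multiple of $(\bar z_i^{\,d-1})_i$ plus a radial vector. It projects to a positive multiple of the gradient of $\rho$ on $\CP$. Consider the solution of $\dot z_i=-\bar z_i^{\,d-1}$ starting at $z$. It satisfies
$$
\frac{d}{dt}\,z_i^d=-d\,|z_i|^{2d-2},
$$
so that each $z_i^d$ moves horizontally to the left and $f$ stays real. As long as $f>0$, the solution remains bounded and projects to a reparametrization of our trajectory. Since $[z]\notin\Delta$, one of the $z_i^d$ starts outside $[0,\infty)$ and thus stays away from $0$. Consequently $f$ decreases at a rate bounded from below, and vanishes after a finite time at a nonzero point of $\C^3$.
\end{proof}

In the rest of this section $X=\CP\#\CPb$, the connected sum being formed inside a smooth closed ball $Q\subset\CP\setminus\Delta$. Thus $\Delta\subset X$. Defects in $X$ are computed with $c_1=3H-E$.

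\begin{prop}\label{lower}
Let $D\subset X\setminus\Delta$ be a connected surface in the class $kH-mE$, where $0<m<k$. Then
$$
\delta(D)\geq2\Bigl(m-\frac kd\Bigr).
$$
\end{prop}

\begin{proof}
Let $N$ be the normal bundle of $\Sigma$, identified with a tubular neighborhood. Apply Lemma~\ref{flow} to the union of $Q$ and of the part of $D$ outside $Q$. This places $D$ in $N\#\CPb$, where its class is $j\Sigma-mE$ with $j=k/d$. The projection $D\to\Sigma$ has degree $j>0$ and $\Sigma$ has positive genus, so $D$ has positive genus.

Now $N$ is an open subset of the ruled surface $\mathbb P(N\oplus\C)$. We may therefore regard $D$ as a surface in the blow-up $Y$ of this ruled surface at one point, which is a K\"ahler surface with $b^+=1$. In $Y$ we have $c_1\cdot\Sigma=\chi(\Sigma)+d^2=3d$ and $c_1\cdot E=1$, as in $X$. Hence $D$ has the same defect in $X$ and in $Y$.

Let $F$ be the class of a fiber. The class $e=F-E$ is represented by a sphere of square $-1$, and
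$$
c_1\cdot e=1,\qquad D\cdot e=j-m,\qquad F\cdot e=0 .
$$
This sphere splits off a summand $\CPb$. Complex conjugation on the summand, isotoped to be the identity on a ball, gives an orientation preserving diffeomorphism of $Y$ that acts on homology by $x\mapsto x+2(x\cdot e)e$. The image $D'$ of $D$ has class $D+2(j-m)e$, whence
$$
\delta(D')=\delta(D)+2(j-m).
$$
Moreover $D'\cdot D'=k^2-m^2>0$ and $D'\cdot F=j>0$. The intersection form is Lorentzian and $F$ is a null class of positive area, so $D'$ lies in the same component of the positive cone as the K\"ahler class. It thus has positive area, and Theorem~\ref{adj} gives $\delta(D')\geq0$.
\end{proof}

\subsection{Pushing a surface off the complex}

\begin{lemma}\label{tubing}
There is a constant $C$, depending only on $d$, with the following property. Let $D\subset X$ be a connected surface in a class $kH-mE$, with $k$ divisible by $d$. Assume that $D$ avoids the edges of $\Delta$ and meets the faces transversally, in $n$ points altogether. Then $D$ is homologous to a connected surface $D'\subset X\setminus\Delta$ with $\delta(D')\leq\delta(D)+Cn$.
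\end{lemma}

\begin{proof}
Orient the cells of $\Delta$. The algebraic intersection numbers of $D$ with the faces form an integral cellular $2$-cochain $\alpha$ with $\|\alpha\|_{\ell^1}\leq n$. It represents the restriction to $\Delta$ of the class dual to $D$. This restriction vanishes, because $[D]=(k/d)\Sigma-mE$ is carried by $X\setminus\Delta$. Hence $\alpha$ is a coboundary. The coboundaries form a free abelian group of finite rank, on which we fix a linear right inverse of the coboundary operator. It provides an integral primitive $\beta$ of $\alpha$ with $\|\beta\|_{\ell^1}\leq C'n$.

The boundary of a small $3$-ball normal to an edge is a null-homologous sphere. It meets each of the $d$ adjacent faces once, and its intersection cochain is, up to sign, the coboundary of that edge. Add to $D$ a total of $\|\beta\|_{\ell^1}$ such spheres, disjoint from $D$ and from one another, and oriented so as to cancel $\alpha$. Join each of them to $D$ by a tube that avoids $\Delta$. The new surface is connected and has the same defect as $D$. It meets $\Delta$ in $n'\leq(1+dC')n$ points, and its algebraic intersection number with every face is zero.

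In each face, pair the positive points with the negative ones and join the pairs by disjoint arcs in the interior of the face. For each arc, remove from the surface two small discs around the endpoints, and insert the tube formed by the small circles normal to the face along the arc. This suppresses all intersections and increases the defect by $n'$.
\end{proof}

\section{A jiggling lemma for divisors}\label{jiggling}

\subsection{Discussion of the statement}

Let $(X,\om)$ be a closed connected symplectic $4$-manifold with rational class $[\om]$, and let $J$ be a compatible almost complex structure. Fix an integer $q>0$ and a Hermitian line bundle with a unitary connection of curvature $-2\pi iq\om$. For $k$ a multiple of $q$, its $(k/q)$-th power $\LL_k$ has curvature $-2\pi ik\om$. Unless otherwise stated, distances and norms refer to the rescaled metric $g_k=k\,\om(\cdot,J\cdot)$. Areas for the metric $g_1$ are denoted by $\Area_J$. We write $\nabla s=\partial s+\db s$ for the splitting of a covariant derivative into its complex linear and antilinear parts.

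For a real linear map $\ell$ from a Euclidean space to a Hermitian line, identified with $\C$, set
$$
\m(\ell)=\min_{|u|=1}\|\re(u\ell)\| .
$$
This is a $1$-Lipschitz function of $\ell$, positive exactly when $\ell$ is onto. If the source is a plane, then $|\ell(v)|\geq\m(\ell)|v|$ and $|\det\ell|=\m(\ell)\|\ell\|$.

\begin{lemma}[Jiggling lemma]\label{jig}
Given $A\geq0$ and an integer $\nu\geq0$, there exists $\eta>0$ with the following property. Let $X,\om,J$ be as above and let $T_1,\dots,T_\nu$ be triangles in $X$. If $k$ is large enough, then for every smooth section $\sigma$ of $\LL_k$ with $\|\sigma\|_{C^2}\leq A$ there is a smooth section $s$ such that
\begin{enumerate}[(a)]
\item $\|s-\sigma\|_{C^2}\leq1$ and $|\db(s-\sigma)|\leq\eta/10$ everywhere,
\item $\m(\nabla s)\geq\eta$ at each zero of $s$,
\item $\m(\nabla s|_{T_i})\geq\eta$ at each zero of $s$ lying in $T_i$.
\end{enumerate}
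\end{lemma}

This is a variant of the theorems of Donaldson \cite{Don} and Mohsen \cite{Mohsen}. Two features will matter. First, $\eta$ does not depend on $X,\om,J$ or on the triangles; only the threshold for $k$ does. Second, $\sigma$ is not assumed to be approximately holomorphic.

\subsection{The proof of the jiggling lemma}\label{peak}

Around $x\in X$, use geodesic normal coordinates $z=(z_1,z_2)$ for $g_k$, associated to a unitary frame. Trivialize $\LL_k$ by parallel transport of a unit vector along the rays. On any ball $|z|\leq R$, and uniformly in all choices, $g_k$ and $J$ converge smoothly to the standard structures of $\C^2$ as $k\to\infty$, and the connection converges to
\begin{equation}\label{model}
d+\frac\pi2\sum_j\,(z_j\,d\bar z_j-\bar z_j\,dz_j).
\end{equation}
The holomorphic sections of this model are the products of $e^{-\pi|z|^2/2}$ with holomorphic functions. Fix a smooth function $\beta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. With the convention $z_0=1$, define the \emph{peak sections}
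$$
\sigma_{x,j}=\beta(|z|/R)\,z_j\,e^{-\pi|z|^2/2},\qquad j=0,1,2 .
$$
There is a universal constant $C_0$ such that, for every $R\geq4$ and for $k$ large enough depending on $R$,
\begin{equation}\label{decay}
|\sigma_{x,j}|+|\nabla\sigma_{x,j}|+|\nabla^2\sigma_{x,j}|\leq C_0\,e^{-|z|^2},\qquad
|\db\sigma_{x,j}|\leq C_0\,e^{-R}e^{-|z|^2}.
\end{equation}
Indeed these estimates hold in the model, where $\db\sigma_{x,j}$ is supported in $|z|\geq R/2$.

We use the Lov\'asz local lemma in the following form (\cite{AS}, Corollary 5.1.2). Consider finitely many events of probability at most $p$, each of which is independent of the family formed by all the others except at most $n$ of them. If $ep(n+1)\leq1$, then with positive probability none of them occurs.

\begin{proof}[Proof of Lemma~\ref{jig}]
In this proof, $C$ denotes constants that depend only on $A$ and $\nu$. The number $R$ will be chosen at the end, $k$ is large depending on $R$ and on the geometric data, and we put $\eta=R^{-5}$.

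Let $\mathcal N\subset X$ be a maximal set of points at mutual distances at least $1$. The unit balls around these points cover $X$, and a ball of radius $t\leq2R+2$ contains at most $C(1+t)^4$ of them. Set
$$
s=\sigma+\sum_{x\in\mathcal N}\ \sum_{j=0}^2 c_{x,j}\,\sigma_{x,j},
$$
where the $c_{x,j}$ are independent and uniformly distributed in a disc $|c|\leq\kappa$. By \eqref{decay}, a universal choice of $\kappa$ ensures that $\|s-\sigma\|_{C^2}\leq1$ and $|\db(s-\sigma)|\leq e^{-R}$. So (a) holds as soon as $R$ is large.

For $x\in\mathcal N$, let $\mathcal B_x$ be the event that (b) or (c) fails somewhere in the closed unit ball around $x$. We claim that
\begin{equation}\label{proba}
\mathbb P(\mathcal B_x)\leq C\eta .
\end{equation}
Fix a point $y$ of that ball, and fix all coefficients other than $c_{x,0},c_{x,1},c_{x,2}$. The pair $(s(y),\partial s(y))\in\C\times\C^2$ is a complex affine function of these three coefficients. As one sees in the model, its linear part has a universally bounded inverse. The law of the pair therefore has density at most $C$ and is supported in a ball of radius $C$. Moreover, by (a), $\nabla s(y)$ is within $\eta$ of $\partial s(y)+\gamma$, where $\gamma=\db\sigma(y)$ is not random.

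\smallskip

\emph{Failure of (b).} Choose an $\eta$-dense set of at most $C\eta^{-4}$ points in the ball. If (b) fails, then at one of these points $y$ we have
$$
|s(y)|\leq C\eta,\qquad \m(\partial s(y)+\gamma)\leq C\eta .
$$
For a complex linear form $\alpha$ one has $\re(u(\alpha+\gamma))=\re(u\alpha+\bar u\bar\gamma)$. Hence $\m(\alpha+\gamma)$ is the distance in $\C^2$ from $\alpha$ to the circle $\{u\bar\gamma:|u|=1\}$. The two conditions thus have probability at most $C\eta^2\cdot\eta^3$. Summing over $y$ gives at most $C\eta$.

\smallskip

\emph{Failure of (c).} For large $k$ the triangle $T_i$ is almost flat at unit scale, and its part in the ball has an $\eta$-dense subset of at most $C\eta^{-2}$ points. If (c) fails, then at one of these points $y$, with tangent plane $P$, we have
$$
|s(y)|\leq C\eta,\qquad \bigl|\det(\partial s(y)+\gamma)|_P\bigr|\leq C\eta .
$$
In suitable unitary coordinates, $P$ is spanned by $(1,0)$ and $(i\cos\theta,\sin\theta)$ with $0\leq\theta\leq\pi/2$. The unit complex linear form $\lambda=(z_1+iz_2)/\sqrt2$ then satisfies $|\det\lambda|_P|\geq1/2$. Along a complex line $\{\alpha+\zeta\lambda:\zeta\in\C\}$ of complex linear forms,
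$$
\det(\alpha+\zeta\lambda+\gamma)|_P=\bigl(|\zeta-\zeta_0|^2-t_0\bigr)\det\lambda|_P
$$
for some $\zeta_0\in\C$ and $t_0\geq0$. The second condition therefore confines $\zeta$ to an annulus or a disc of area at most $C\eta$. By Fubini's theorem the two conditions have probability at most $C\eta^2\cdot\eta$. Summing over $y$ and $i$ completes the proof of \eqref{proba}.

\smallskip

The event $\mathcal B_x$ depends only on the coefficients attached to points within distance $R+1$ of $x$. It is thus independent of the family of all $\mathcal B_{x'}$ with $x'$ at distance more than $2R+2$ from $x$, and this family omits at most $CR^4$ events. Since $\eta R^4=1/R$, the local lemma applies when $R$ is large enough in terms of $A$ and $\nu$.
\end{proof}

\subsection{The zero set}

By (b), the set $D=s^{-1}(0)$ is a surface. With its natural orientation it represents the class $k[\om]$.

\begin{lemma}\label{zeros}
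In the situation of Lemma~\ref{jig}, assume that $|\db\sigma|\leq\eta/10$ outside a union of $n\geq0$ closed unit balls. There is a constant $C$, depending only on $A$ and $\nu$, such that for large $k$
\begin{enumerate}[(i)]
\item $D$ meets $T_i$ transversally, in at most $Ck\Area_J(T_i)$ points,
\item $|\delta(D)|\leq Cn$,
\item if $b^+(X)=1$, then $D$ has at most $1+Cn$ components.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Enlarge $T_i$ to a triangle $T_i'$ of at most twice the area that contains $T_i$ in its interior. By (c), the $C^2$ bound and Taylor's formula, the zeros of $s$ in $T_i$ are at mutual distances at least $c=c(A,\nu)>0$. For large $k$, the discs of radius $c/2$ around them in $T_i'$ are disjoint and have $g_k$-area at least $c^2/2$. The $g_k$-area of $T_i'$ is at most $2k\Area_J(T_i)$, and the bound follows.

\smallskip

Two observations are needed for the other items. By (b), the $C^2$ bound and the implicit function theorem, $D$ has second fundamental form at most $C$, and within a definite distance of any of its points it is a single graph over its tangent plane. A ball of radius $2$ therefore meets at most $C$ components of $D$, in a set of $g_k$-area at most $C$. Next, at the points of $D$ outside the $n$ balls we have $|\db s|\leq\eta/5$ and $|\nabla s|\geq\eta$, so that $|\db s|<|\partial s|$. This implies that $\om$ is positive on $D$ at these points (\cite{Don}, Proposition 3).

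\smallskip

(ii) Unit self-dual $2$-forms correspond to orthogonal complex structures inducing the orientation of $X$. The first Chern class of the structure defined by a unit section $v$ of $\Lambda^+$ is the Euler class of the plane bundle $v^\perp\subset\Lambda^+$, oriented by a fixed convention. Along $D$, let $v_0$ correspond to $J$, and let $v_1$ correspond to the positive quarter turn in the tangent and normal planes of $D$. The associated Euler numbers are $c_1\cdot D$ and $\chi(D)+D\cdot D$, and their difference is $\delta(D)$.

The product $\langle v_0,v_1\rangle$ has the sign of $\om|_D$, so it is positive outside the $n$ balls. Choose a smooth function $\xi:X\to[0,1]$ with $|d\xi|\leq2$, equal to $1$ on these balls and to $0$ outside the concentric balls of radius $2$. The section $(1-\xi)v_0+\xi v_1$ has norm at least $1/2$; let $v$ be its normalization. Then $v$ is homotopic to $v_1$, and $|\nabla v|\leq C$. By the Gauss equation, the induced connections on $v^\perp$ and $v_0^\perp$ have curvature at most $C$. They coincide outside the balls of radius $2$. Their Euler numbers therefore differ by at most $Cn$.

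\smallskip

(iii) At most $Cn$ components meet the $n$ balls. Any other component $D_0$ is symplectic, so that $D_0\cdot D_0=D_0\cdot D=k\int_{D_0}\om>0$. Two such components would span a positive definite plane in homology.
\end{proof}

\section{Barriers that are Lagrangian in the mean}\label{integral}

\subsection{The integral estimate}

Since the constant in Lemma~\ref{zeros} is independent of $J$, we are free to choose $J$ so as to make the area of $\Delta$ as small as possible.

\begin{lemma}\label{area}
Let $\om$ be a symplectic form on the manifold $X\supset\Delta$ of Section~\ref{complex}, and let $\eps>0$. There is a compatible $J$ such that $\Area_J(\Delta)\leq\int_\Delta|\om|+\eps$.
\end{lemma}

\begin{proof}
Let $u,v$ be independent vectors in a symplectic vector space. The infimum, over all compatible complex structures, of the area of the parallelogram they span is $|\om(u,v)|$. If $\om(u,v)\neq0$, this value is attained by a structure that preserves their plane. If $\om(u,v)=0$, then for any $t>0$ there is a structure for which $tu,tv$ are orthonormal.

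Fix a compatible structure $J_0$, with area element $dA$ on $\Delta$, and fix $\eps'>0$. By the above, each point of an open face has a neighborhood on which some compatible structure induces an area element at most $|\om|+\eps'dA$. By Vitali's covering theorem there are finitely many disjoint open balls $U_i\subset X$, each with such a structure $J_i$ defined on all of $X$, that cover $\Delta$ up to a set of $dA$-measure $\eps'$. Join $J_0$ to $J_i$ by a smooth path $J_i^t$ of compatible structures. Set $J=J_i^{\xi_i}$ on $U_i$ and $J=J_0$ elsewhere, where $\xi_i:U_i\to[0,1]$ is smooth with compact support. As the $\xi_i$ tend to $1$ pointwise, the area elements stay bounded. Hence $\Area_J(\Delta)$ tends to a limit that is at most $\int_\Delta|\om|+\eps'\Area_{J_0}(\Delta)+\eps'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{barrier}]
Consider a symplectic ball of rational capacity $r$ in $\CP\setminus\Delta$, and blow it up. We obtain a symplectic form on $X=\CP\#\CPb$, still denoted by $\om$, which is unchanged near $\Delta$. Its class is $H-rE$ and $c_1=3H-E$. Since its volume is positive, $r<1$.

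Choose $J$ as in Lemma~\ref{area}. Apply Lemmas~\ref{jig} and~\ref{zeros} with $\sigma=0$, $A=0$, $n=0$ and with the $\nu=d^2$ faces of $\Delta$, for a large $k$ divisible by $dq$. This gives a connected surface $D$ in the class $kH-krE$, with $\delta(D)=0$. It is transverse to the closed faces, and the sum of the numbers of its intersection points with them is at most $Ck\bigl(\int_\Delta|\om|+\eps\bigr)$, where $C$ depends only on $d$. A $C^1$-small isotopy makes $D$ avoid the edges without increasing this sum.

Lemma~\ref{tubing} turns $D$ into a connected surface $D'\subset X\setminus\Delta$, to which Proposition~\ref{lower} applies. Thus
$$
2k\Bigl(r-\frac1d\Bigr)\leq\delta(D')\leq 2C_d\,k\Bigl(\int_\Delta|\om|+\eps\Bigr)
$$
for a constant $C_d$ that depends only on $d$. Divide by $2k$ and let $\eps$ tend to $0$.
\end{proof}

\subsection{Surrounding a cylinder by barriers}

\begin{lemma}\label{family}
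Let $a,b,\eps>0$. For $d$ large, put $S=d(a+\eps)$ and regard $B(b)\subset B(S)$ as a subset of $(\CP,S\FS)$. There exist Hamiltonian diffeomorphisms $h_g$ of $\CP$, indexed by a probability space $G$, and a constant $C$ such that
\begin{enumerate}[(i)]
\item $h_g(\Delta_d)$ is disjoint from $Z(a)\cap B(b)$ for all $g$,
\item for every Borel function $F\geq0$ on $\CP$,
$$
\int_G\Bigl(\int_{h_g(\Delta_d)}F\,dA\Bigr)dg\leq C\int_{\CP}F .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The rays of $\Gamma$ cut the disc $\DD(S-b-1)$ into sectors of area $a+\eps-(b+1)/d$, which exceeds $a$ for large $d$. So there is a compactly supported Hamiltonian isotopy of this disc that carries $\overline{\DD(a)}$ into an open sector. Multiply its Hamiltonian by a function of $z_2$ that equals $1$ near $\overline{\DD(b)}$ and is supported in $\DD(b+1)$. The resulting Hamiltonian diffeomorphism $h$ is supported in $B(S)$. It sends the compact set $K=\overline{\DD(a)}\times\overline{\DD(b)}$ into the complement of $\Delta_d$.

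Let $G\subset PU(3)$ be a neighborhood of the identity such that $g(\Delta_d)\cap h(K)=\emptyset$ for $g\in G$. Give it the normalized Haar measure and set $h_g=h^{-1}\circ g$. Then (i) holds. For each $x$, the map $g\mapsto g(x)$ sends the Haar measure of $PU(3)$ to a fixed multiple of the volume of $\CP$. Since $h^{-1}$ preserves volume and distorts areas by a bounded factor, (ii) follows from Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{L1}]
Take $d$, $S$ and $h_g$ from Lemma~\ref{family}, and extend $\om$ to $\CP$ by $S\FS$. Evaluating on the line at infinity shows that $[\om]=SH$ and $c_1(\om)=3H$. Theorem~\ref{barrier}, applied to $S^{-1}h_g^*\om$, gives
$$
w\bigl(Z(a)\cap B(b),\om\bigr)\leq \frac Sd+C_d\int_{h_g(\Delta_d)}|\om|
\leq a+\eps+C_d\int_{h_g(\Delta_d)}|\om-S\FS|\,dA ,
$$
because the faces of $h_g(\Delta_d)$ are Lagrangian for $\FS$. It remains to average over $g$. The difference $\om-S\FS$ equals $\om-\om_o$ on $B(b)$, where the Fubini--Study and Euclidean metrics are comparable, and it vanishes elsewhere.
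\end{proof}

\section{Lipschitz barriers}\label{lipschitz}

Theorem~\ref{Lip} does not follow from Theorem~\ref{L1}, since we have no control on the derivatives of the approximating diffeomorphisms. We construct instead a surface that avoids the Lipschitz barrier exactly. Disjointness, unlike an integral estimate, persists under uniform approximation.

\subsection{Surfaces avoiding a Lipschitz Lagrangian}

We give $\Delta$ the distance induced from $\CP$. A path in $\Delta$ is \emph{polygonal} if it is made of finitely many segments, each of which is straight in the coordinates $(t_0,t_1,t_2)$ of some face. The local description $\Gamma\times\Gamma$ shows that any two points of $\Delta$ are joined by a polygonal path of length at most a constant times their distance.

\begin{prop}\label{avoid}
Let $(X,\om)$ be a closed connected symplectic $4$-manifold with rational class and $b^+=1$. Let $u:\Delta\to X$ be a bi-Lipschitz embedding such that $u^*\om=0$ almost everywhere on each face. Then, for all large multiples $k$ of some integer, the class $k[\om]$ is represented by a connected surface $D_k\subset X\setminus u(\Delta)$, and $\delta(D_k)=o(k)$.
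\end{prop}

\begin{proof}
Fix $J$ and $q$ as in Section~\ref{jiggling}, let $k$ be a multiple of $dq$, and put $L=u(\Delta)$. Distances in $X$ refer to $g_k$ and are denoted by $d_k$. Constants may now depend on everything except $k$.

\medskip

\emph{Step 1: a parallel section along $L$.} Stokes' formula $\int_{\partial t}f_1\,df_2=\int_t df_1\wedge df_2$ holds for Lipschitz functions on a planar triangle $t$, by smooth approximation. Hence $\LL_q$ has trivial holonomy around the image of the boundary of any small straight triangle in a face. The holonomy along images of polygonal loops therefore factors through $\pi_1(\Delta)=\Z/d$, and it is trivial for $\LL_k$. We obtain a unit section $\tau$ of $\LL_k|_L$ that is parallel along the images of polygonal paths.

For $y\in L$, let $\tau_y$ be the extension of $\tau(y)$ by parallel transport along the geodesic rays from $y$. Let $x\in L$ be another point, and use the chart and trivialization centered at $x$. The argument of $\tau_y(x)/\tau(x)$ is, up to sign, the imaginary part of the integral of the connection form along the image of a short polygonal path from $x$ to $y$. By \eqref{model},
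\begin{equation}\label{phase}
\bigl|\arg\bigl(\tau_y(x)/\tau(x)\bigr)\bigr|\leq C\,d_k(x,y)^2\qquad\text{whenever } d_k(x,y)\leq1 .
\end{equation}
Suppose next that $u$ is differentiable at a point $p$ of an open face. Take $x=u(p)$ and $y=u(p+v/\sqrt k)$, with $v$ fixed. In the chart centered at $x$, the paths $t\mapsto u(p+tv/\sqrt k)$, $0\leq t\leq1$, have bounded speed. They converge uniformly to the radial segment $t\mapsto t\,du_p(v)$, along which the connection form of \eqref{model} vanishes. Consequently
\begin{equation}\label{limit}
d_k(x,y)\to|du_p(v)|_{g_1},\qquad \tau_y(x)/\tau(x)\to1\qquad(k\to\infty).
\end{equation}

\emph{Step 2: a section that is large on most of $L$.} Let $\mu$ be the image under $u$ of $k$ times the area measure of $\Delta$. Since $u$ is bi-Lipschitz, a ball of radius $t$ has $\mu$-measure at most $Ct^2$. It has measure at least $t^2/C$ if it is centered on $L$ and $t\leq1$. Let $R_k$ tend to infinity slowly enough for \eqref{decay} to hold with $R=R_k$, and superpose peak sections as in \cite{AGM}:
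$$
\sigma^0(x)=\int_L\beta\bigl(d_k(x,y)/R_k\bigr)\,e^{-\pi d_k(x,y)^2/2}\,\tau_y(x)\,d\mu(y).
$$
By \eqref{decay}, the norm $\|\sigma^0\|_{C^2}$ is bounded and $\db\sigma^0$ tends to $0$ uniformly. Let $p$ be a point of differentiability as above. The change of variables $y=u(p+v/\sqrt k)$, together with \eqref{limit} and dominated convergence, gives
$$
\frac{\sigma^0(u(p))}{\tau(u(p))}\longrightarrow\int_{T_p\Delta}e^{-\pi|du_p(v)|_{g_1}^2/2}\,dv\;\geq\;\frac{2}{\mathrm{Lip}(u)^2}.
$$
The domination comes from the Lipschitz bound on $u^{-1}$, which also shows that the other faces contribute nothing in the limit. Multiply $\sigma^0$ by a constant so that all these limits are at least $4$, and set $F=\re(\sigma^0/\tau)$ on $L$. By Rademacher's theorem, the area of $\{F\circ u\leq3\}$ tends to $0$. In other words,
\begin{equation}\label{small}
\mu\{F\leq3\}=o(k).
\end{equation}

\emph{Step 3: correction on the rest of $L$.} Since $\tau$ is parallel and $\nabla\sigma^0$ is bounded, $F$ is Lipschitz for $d_k$, uniformly in $k$. Using also \eqref{phase}, fix $c\in(0,\frac12)$ such that, for $x,y\in L$ with $d_k(x,y)\leq2c$,
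$$
|F(x)-F(y)|\leq1,\qquad \re\bigl(\tau_y(x)/\tau(x)\bigr)\geq\tfrac12 .
$$
Let $y_1,\dots,y_n$ be a maximal set of points of $\{F\leq2\}$ at mutual distances at least $c$. The open balls of radius $c/2$ around them are disjoint, have $\mu$-measure bounded from below, and meet $L$ inside $\{F\leq3\}$. By \eqref{small}, $n=o(k)$. Put $M=4+2\sup|\sigma^0|$ and
$$
\sigma=\sigma^0+M\sum_{i=1}^n\beta\bigl(d_k(\cdot,y_i)/2c\bigr)\,\tau_{y_i}.
$$
On $L$, each new term adds a nonnegative amount to $\re(\sigma/\tau)$, and it adds at least $M/2$ within distance $c$ of $y_i$. Hence $\re(\sigma/\tau)\geq2$ on all of $L$. The supports of the new terms overlap with bounded multiplicity, so that $\|\sigma\|_{C^2}\leq A$ for some $A$ independent of $k$. Outside the $n$ unit balls centered at the $y_i$ we have $\sigma=\sigma^0$.

\medskip

\emph{Step 4: conclusion.} Apply Lemma~\ref{jig} to $\sigma$, with $\nu=0$. The section $s$ satisfies $|s|\geq1$ on $L$, so its zero set avoids $L$. For large $k$ Lemma~\ref{zeros} applies, and shows that the zero set has defect $O(n)$ and at most $1+O(n)$ components. The set $L$ is a Lipschitz image of a $2$-complex, so generic arcs in $X$ miss it. We may thus join the components by $O(n)$ tubes in $X\setminus L$. The result is a connected surface of defect $O(n)=o(k)$.
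\end{proof}

\subsection{Non-squeezing}

\begin{prop}\label{lipbarrier}
Let $\Psi$ be a homeomorphism of $\CP$ that is a uniform limit of diffeomorphisms acting trivially on homology. Assume that $u=\Psi|_\Delta$ is bi-Lipschitz and that $u^*\FS=0$ almost everywhere on each face. Then $w(\CP\setminus\Psi(\Delta),\FS)\leq1/d$.
\end{prop}

\begin{proof}
Blow up a symplectic ball of rational capacity $r$ in the complement of $\Psi(\Delta)$, inside a slightly larger closed ball $Q$ that is still disjoint from $\Psi(\Delta)$. As before, $r<1$. Proposition~\ref{avoid} provides connected surfaces $D_k$ in the classes $kH-krE$ that avoid $\Psi(\Delta)$ and have defect $o(k)$.

For each $k$, choose an approximating diffeomorphism $\psi_k$ so close to $\Psi$ that $\psi_k(\Delta)$ avoids $Q$ and $D_k$. Transport $Q$ and $D_k$ by $\psi_k^{-1}$. We are then in the situation of Proposition~\ref{lower}, with the same homology class and the same defect. Hence $2k(r-1/d)\leq\delta(D_k)=o(k)$, and $r\leq1/d$.
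\end{proof}

This is the only place where smoothability enters the proof of Theorem~\ref{Lip}.

\begin{proof}[Proof of Theorem~\ref{Lip}]
Let $K\subset\Phi(Z(a))$ be a symplectic ball of capacity $r$, and let $\eps>0$. Choose $b$ such that $B(b)$ contains $\Phi^{-1}(K)$ and the supports of $\Phi$ and of its approximations. Take $d$, $S$ and $h_g$ from Lemma~\ref{family}, and extend all our maps to $\CP$ by the identity.

The points where $\Phi$ fails to have a symplectic derivative lie in a Borel set of measure zero. By Lemma~\ref{family}(ii), there is a $g$ for which $h_g(\Delta)$ meets this set in zero area. The chain rule shows that $\Psi=\Phi\circ h_g$ satisfies the assumptions of Proposition~\ref{lipbarrier}. By Lemma~\ref{family}(i), $\Psi(\Delta)$ is disjoint from $K$. After rescaling the form we get $r\leq S/d=a+\eps$, which proves the first assertion. The second one follows by applying the first to $\Phi^{-1}$.
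\end{proof}

\section{Several Consequences}\label{consequences}

Let us call a compactly supported homeomorphism $\Phi$ of $\R^4$ \emph{non-expanding} if $w(\Phi(Z),\om_o)\leq a$ whenever $Z$ is the image of a cylinder $Z(a)$ under an affine symplectic map. Conjugating by affine maps in Theorem~\ref{Lip} shows that smoothable Lipschitz symplectomorphisms have this property. The next lemma is the classical passage from non-squeezing to $C^0$-rigidity (compare \cite{MS}, Section 12.2).

\begin{lemma}\label{closed}
\begin{enumerate}[(i)]
\item A homeomorphism that is a uniform limit of non-expanding homeomorphisms supported in a common ball is non-expanding.
\item A non-expanding diffeomorphism is symplectic.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\Phi_j\to\Phi$ and $K\subset\Phi(Z)$ is compact, then $\Phi_j^{-1}(K)\subset Z$ for large $j$.

(ii) Let $\varphi$ be the inverse of the diffeomorphism and let $A=d\varphi_x$. Suppose that two linear functions have Poisson brackets $\{f_1,f_2\}=1$ and $\{f_1A,f_2A\}=\pm\lambda$, with $0<\lambda<1$. Complete $(f_1A,\pm f_2A)/\sqrt\lambda$ to linear symplectic coordinates centered at $x$, and $(f_1,f_2)$ to linear symplectic coordinates centered at $\varphi(x)$. In these coordinates $A$ sends $B(r)$ into $Z(\lambda r)$. For $\lambda<\lambda'<1$ and small $r$, the map $\varphi$ then sends $B(r)$ into $Z(\lambda'r)$, which is excluded.

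By homogeneity and density, $|\{f_1A,f_2A\}|\geq|\{f_1,f_2\}|$ for all linear $f_1,f_2$. For fixed $f_1\neq0$, the two brackets are thus nonzero linear functions of $f_2$ with the same kernel. It follows that they are proportional as bilinear forms. Hence $\varphi^*\om_o=c\,\om_o$ for some function $c$. Closedness gives $dc\wedge\om_o=0$, so $c$ is constant, and $c=1$ outside the support.
\end{proof}

\begin{cor}\label{L1limit}
Let $\psi_j$ be diffeomorphisms of $\R^4$, supported in a common ball and converging uniformly to a homeomorphism $\Phi$. If $\psi_j^*\om_o\to\om_o$ in $L^1$, then $\Phi$ is non-expanding.
\end{cor}

\begin{proof}
After an affine conjugation it is enough to consider $Z(a)$. Let $K\subset\Phi(Z(a))$ be a symplectic ball of capacity $r$, and let $B(b)$ contain $K$ and all the supports. For large $j$, the set $\psi_j^{-1}(K)$ lies in $Z(a)\cap B(b)$. It is a symplectic ball of capacity $r$ for $\psi_j^*\om_o$. Apply Theorem~\ref{L1} and let $j\to\infty$ to obtain $r\leq a+\eps$ for every $\eps>0$.
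\end{proof}

\begin{proof}[Proof of Theorem~\ref{EG}]
Item (i) follows from Corollary~\ref{L1limit} and Lemma~\ref{closed}.

For (ii), let $\Phi_j$ be smoothable Lipschitz symplectomorphisms of $(M,\om)$ converging uniformly to a diffeomorphism $\psi$. Fix $x\in M$, a Darboux chart $U$ around $\psi(x)$, and a compact neighborhood $V$ of $x$ with $\psi(V)\subset U$. Let $g$ be a smooth symplectomorphism supported in $V$. For large $j$, the map $\Phi_jg\Phi_j^{-1}$ is a Lipschitz symplectomorphism supported in a fixed compact subset of $U$. Conjugating $g$ by the approximations of $\Phi_j$ shows that it is smoothable as a map of $\R^4$. By Theorem~\ref{Lip} and Lemma~\ref{closed}, the limit $\psi g\psi^{-1}$ is symplectic. This means that $g$ preserves $\psi^*\om$.

We can choose $g$ fixing $x$, with an arbitrary symplectic derivative there. Hence $(\psi^*\om)_x$ is invariant under the linear symplectic group, and is a multiple of $\om_x$. As above, $\psi^*\om=c\,\om$ for a constant $c$. Finally, for large $j$, the Lipschitz map $\Phi_j$ is a limit, uniformly and in $W^{1,2}$, of smooth maps homotopic to $\psi$. Therefore
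$$
c\int_M\om\wedge\om=\int_M\psi^*\om\wedge\om=\int_M\Phi_j^*\om\wedge\om=\int_M\om\wedge\om ,
$$
and $c=1$.
\end{proof}

The coefficients of $\psi^*\om_o$ are quadratic in $d\psi$, so that convergence of maps in $W^{1,2}$ implies convergence of the pulled-back forms in $L^1$. Corollary~\ref{L1limit} thus covers maps with unbounded derivative as well.

\begin{cor}
Let $\Phi$ be a homeomorphism of $\R^4$ that is a limit, uniformly and in $W^{1,2}_{\rm loc}$, of diffeomorphisms supported in a common ball. If $\Phi^*\om_o=\om_o$ almost everywhere, then $\Phi(Z(a))$ contains no symplectic ball of capacity greater than $a$.
\end{cor}

We end with a lower bound on how far from symplectic a diffeomorphism must be in order to violate Gromov's theorem. It may be compared with the bound of order $L^{-2}$ obtained in \cite{SSVZ} for the volume that an $L$-Lipschitz symplectic embedding of a ball leaves outside a thinner cylinder.

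\begin{cor}
Let $0<a<r<b$. There exists $c>0$ such that every diffeomorphism $\psi$ supported in $B(b)$ with $\psi(Z(a))\supset B(r)$ satisfies
$$
\int_{\R^4}|\psi^*\om_o-\om_o|\geq c .
$$
If moreover $\psi$ is $L$-Lipschitz, then the set where it is not symplectic has volume at least $c'L^{-2}$, where $c'>0$ depends only on $a,r,b$.
\end{cor}

\begin{proof}
The width of $Z(a)\cap B(b)$ for the form $\psi^*\om_o$ is at least $r$. Apply Theorem~\ref{L1} with $\eps=(r-a)/2$. For the second assertion, note that $L\geq1$, so that the integrand is bounded by a universal multiple of $L^2$.
\end{proof}

\begin{thebibliography}{SSVZ21}

\bibitem[AGM01]{AGM} D.~Auroux, D.~Gayet and J.-P.~Mohsen.
Symplectic hypersurfaces in the complement of an isotropic submanifold.
\emph{Math. Ann.}, 321:739--754, 2001.

\bibitem[AS16]{AS} N.~Alon and J.~Spencer.
\emph{The Probabilistic Method}. Fourth edition, Wiley, 2016.

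\bibitem[BD21]{BD} M.~Bertelson and J.~Distexhe.
PL approximations of symplectic manifolds. arXiv:2112.10118, 2021.

\bibitem[Bir01]{Biran} P.~Biran.
Lagrangian barriers and symplectic embeddings.
\emph{Geom. Funct. Anal.}, 11:407--464, 2001.

\bibitem[Cer68]{Cerf} J.~Cerf.
\emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois ($\Gamma_4=0$)}.
Lecture Notes in Math. 53, Springer, 1968.

\bibitem[Don96]{Don} S.~K.~Donaldson.
Symplectic submanifolds and almost-complex geometry.
\emph{J. Differential Geom.}, 44:666--705, 1996.

\bibitem[DS89]{DS} S.~K.~Donaldson and D.~Sullivan.
Quasiconformal 4-manifolds.
\emph{Acta Math.}, 163:181--252, 1989.

\bibitem[Eli87]{Eli} Y.~Eliashberg.
A theorem on the structure of wave fronts and its application in symplectic topology.
\emph{Funct. Anal. Appl.}, 21:227--232, 1987.

\bibitem[Gro85]{Gromov} M.~Gromov.
Pseudo holomorphic curves in symplectic manifolds.
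\emph{Invent. Math.}, 82:307--347, 1985.

\bibitem[Jok21]{Jok} D.~Joksimovi\'c.
No symplectic-Lipschitz structures on $S^{2n\geq4}$. arXiv:2106.04290, 2021.

\bibitem[Kro99]{Kron} P.~B.~Kronheimer.
Minimal genus in $S^1\times M^3$.
\emph{Invent. Math.}, 135:45--61, 1999.

\bibitem[LL95]{LiLiu} T.-J.~Li and A.~Liu.
Symplectic structure on ruled surfaces and a generalized adjunction formula.
\emph{Math. Res. Lett.}, 2:453--471, 1995.

\bibitem[LL02]{LiLi} B.-H.~Li and T.-J.~Li.
Symplectic genus, minimal genus and diffeomorphisms.
\emph{Asian J. Math.}, 6:123--144, 2002. arXiv:math/0108227.

\bibitem[Moh13]{Mohsen} J.-P.~Mohsen.
Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces.
arXiv:1307.0837, 2013.

\bibitem[MS17]{MS} D.~McDuff and D.~Salamon.
\emph{Introduction to Symplectic Topology}. Third edition, Oxford University Press, 2017.

\bibitem[M\"ul18]{Muller} S.~M\"uller.
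Epsilon-non-squeezing and $C^0$-rigidity of epsilon-symplectic embeddings.
arXiv:1805.01390, 2018.

\bibitem[Mun60]{Munkres} J.~Munkres.
Obstructions to the smoothing of piecewise-differentiable homeomorphisms.
\emph{Ann. of Math.}, 72:521--554, 1960.

\bibitem[SSVZ21]{SSVZ} K.~Sackel, A.~Song, U.~Varolgunes and J.~J.~Zhu.
On certain quantifications of Gromov's non-squeezing theorem. With an appendix by J.~Brendel.
arXiv:2105.00586, 2021.

\end{thebibliography}
\end{document}
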